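\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\intr}{int}
\newcommand{\Heis}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Omitted and Deficient Values]{On Omitted and Deficient Values of
Quasimeromorphic Mappings on the First Heisenberg Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite subset of the first Heisenberg group is the set of
values omitted by a quasiregular mapping of the group into itself. We also
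construct quasimeromorphic mappings with arbitrarily prescribed positive defects
at any finite set of two or more points. Hence the bounds in the Picard theorem
and in the defect relation on this group must depend on the distortion. The
mappings are obtained from mappings of Latt\`es type by cancelling zeros against
poles with Legendrian surgery.
\end{abstract}

\maketitle

\section*{Introduction}

A nonconstant meromorphic function in the plane omits at most two values, and by
R.~Nevanlinna's theorem the sum of its defects is at most two. The inverse
problem of value distribution theory asks whether there are any other
restrictions. D.~Drasin~\cite{Dr} showed that there are none.

For the quasiregular mappings of $\R^n$, $n\ge3$, introduced by
Yu.~G.~Reshetnyak, the answer is different. V.~A.~Zorich~\cite{Zo} found a
mapping that omits a point. S.~Rickman~\cite{R1} bounded the number of omitted
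values in terms of $n$ and the distortion $K$. He then showed that in $\R^3$
every finite set can be omitted~\cite{R2}, and he solved the inverse problem in
that dimension~\cite{R3}. D.~Drasin and P.~Pankka~\cite{DP} extended the result
on omitted sets to all dimensions.

The direct theorems have counterparts on $\Heis$-type Carnot groups.
J.~Heinonen and I.~Holopainen~\cite{HH} proved a Picard theorem. I.~Markina and
S.~Vodopyanov~\cite{MV} proved the defect relation
\begin{equation}\label{defrel}
\limsup_{r\to\infty,\ r\notin E}\ \sum_{j}
\Big(1-\frac{n(r,a_j)}{\nu(r,1)}\Big)_+\le C(Q,K),
\qquad \int_E\frac{dr}{r}<\infty,
\end{equation}
where $Q$ is the homogeneous dimension. These results do not say whether the
Heisenberg group behaves like the plane, with an absolute bound, or like space.
For the first Heisenberg group $\Heis$, K.~F\"assler, A.~Lukyanenko and
J.~Tyson~\cite{FLT} list as open even the question whether a nonconstant
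quasiregular mapping $\Heis\to\Heis$ can omit one point. The Euclidean
constructions are piecewise linear and do not apply, because a quasiregular
mapping of $\Heis$ has to preserve the contact structure.

In this paper we show that $\Heis$ behaves like space. We start from a mapping
that takes every value in every cell of a fine decomposition of $\Heis$, and we
compose it with a slowly varying dilation of the target. We then remove the
unwanted preimages in pairs. Removing one pair attaches a handle to $\Heis$, and
a half twist of the branch locus cancels this handle. The pairing is supplied by
a flow of curves through several domains with a common boundary.

Several ingredients are borrowed. Interwoven domains go back to
Rickman~\cite{R2}, and the functions we put on them imitate the potentials in the
proof of the Picard theorem by A.~Eremenko and J.~Lewis~\cite{EL}. The flow is
built in the spirit of E.~Calabi~\cite{Ca}. Mappings of Latt\`es type in space
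are due to V.~Mayer~\cite{May}. For mappings that equal the identity outside a
ball, compare the conformal traps in \cite{Mar,BFP}. Changing a covering
manifold by a half twist of the branch locus is classical, see \cite{BE}. Its
contact version appears in \cite{Gi,Pl}.

Section~1 contains the definitions, including that of a flow system. In
Section~2 we construct flow systems with any number of domains. Section~3 deals
with mappings of Latt\`es type whose scale varies from point to point. In
Section~4 we pair zeros with poles and cancel them. The two main theorems are
proved in Sections~5 and~6. They read as follows.

\begin{theorem}\label{T1}
For every finite set $P\subset\Heis$ there is a quasiregular mapping
$f:\Heis\to\Heis$ with $f(\Heis)=\Heis\setminus P$. For $P=\{0\}$ it can be
chosen so that $\log|f(x,y,t)|-x$ is bounded.
\end{theorem}

\begin{theorem}\label{T2}
Let $a_1,\dots,a_q$, $q\ge2$, be distinct points of $\overline\Heis$, and let
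$\Delta_1,\dots,\Delta_q\in(0,1]$. There are a quasimeromorphic mapping
$f:\Heis\to\overline\Heis$ and a set $E\subset[1,\infty)$ with
$\int_E dr/r<\infty$ such that
$$
\lim_{r\to\infty,\ r\notin E}\Big(1-\frac{n(r,a)}{\nu(r,1)}\Big)=
\begin{cases}\Delta_j&\text{if }a=a_j,\\ 0&\text{for every other }
a\in\overline\Heis.\end{cases}
$$
\end{theorem}

Thus, on $\Heis$, the best constant in \eqref{defrel} tends to infinity with
$K$. The proofs use contact topology in dimension three, and they give no
explicit bound for the distortion. We do not treat infinitely many deficient
values.

\section{Notations and definitions}

We write $\Heis=\mathbb C\times\R$, $z=x+iy$, with the product
$(z,t)(z',t')=(z+z',t+t'-\frac12(xy'-yx'))$ and the dilations
$\delta_\lambda(z,t)=(\lambda z,\lambda^2t)$. The contact form
$\alpha=dt+\frac12(x\,dy-y\,dx)$ vanishes on the orthonormal fields
$X=\partial_x+\frac y2\partial_t$ and $Y=\partial_y-\frac x2\partial_t$. We put
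$\nabla_0u=(Xu,Yu)$. The Carnot--Carath\'eodory distance is $d$, its balls are
$B(x,r)$, and $|\cdot|$ is the Kor\'anyi norm. We use the lattice
$\Gamma=(\sqrt2\,\Z)^2\times\Z$. The Cayley transform identifies
$\overline\Heis=\Heis\cup\{\infty\}$ conformally with the standard contact
sphere $S^3$. All contactomorphisms preserve coorientations.

A continuous, open, discrete and sense-preserving mapping of class
$W^{1,4}_{\rm loc}$ is \emph{quasiregular} if $|D_Hf|^4\le KJ(\cdot,f)$ almost
everywhere. Such mappings into $\overline\Heis$ are called
\emph{quasimeromorphic}. As in \cite{MV}, $n(r,a)$ is the number of $a$-points in
$\{|x|<r\}$, counted with multiplicity, and $\nu(r,1)$ is the average of
$n(r,\cdot)$ over the unit sphere. We only use that this average is taken with
respect to a probability measure without atoms.

The symbols $C$, $c$, $\lesssim$, $\approx$ and the word ``bounded'' refer to
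constants independent of position and scale.

\subsection{Contact topology}
We use the following facts.
\begin{itemize}
\item[(F1)] Contact isotopies are generated by Hamiltonians, so they can be cut
off. Two contact embeddings of a standard ball into a connected contact manifold
differ by a contact isotopy \cite[Chapter~2]{Ge}.
\item[(F2)] An arc can be uniformly approximated by embedded horizontal arcs
with the same ends \cite[Chapter~3]{Ge}. The endpoint map is a submersion at each
nonconstant horizontal curve. Hence a $C^1$-small horizontal perturbation can
move the ends of such a curve freely, or make its interior avoid finitely many
given curves.
\item[(F3)] Contact connected sums, including those of a manifold with itself,
and Legendrian surgeries preserve strong symplectic fillability. Fillable contact
$3$-manifolds are tight. See \cite{We} and \cite[Chapter~6]{Ge}.
\item[(F4)] Two tight contact structures on a $3$-ball that agree near the
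boundary are isotopic relative to the boundary \cite{El}.
\item[(F5)] Let a horizontal knot be the core of an annulus transverse to a Reeb
field. Cutting along the annulus and regluing by the contact lift of a positive
Dehn twist is Legendrian surgery on the knot \cite{Av}.
\end{itemize}

The winding map $w(z,t)=(z^2/(\sqrt2|z|),t)$ preserves $\alpha$, is Lipschitz,
and is quasiregular. We call a mapping between contact $3$-manifolds
\emph{simple} if near each point it is either a contactomorphism or equals $w$ in
suitable contact charts. Its branch set $B_f$ consists of smooth curves
transverse to the contact planes.

\subsection{Data of finite type}
A \emph{scale function} on an open set $O\subset\Heis$ is a positive function
$\ell$ with small Lipschitz constant such that the length metric $d_\ell$ with
element $ds/\ell$ is complete on $O$. A \emph{site} is a pair $(p,k)$ with
$p\in O\cap\delta_{2^k}\Gamma$ and $\ell(p)/4\le2^k\le\ell(p)$. Its \emph{cell} is
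$B(p,C2^k)$, where $C$ is fixed so that the cells cover $O$.

Consider a collection of mappings, curves, marked points and relations between
points at bounded $d_\ell$-distance. It has \emph{finite type} if, for each $R$,
its restrictions to the cells within distance $R$ of a site $(p,k)$, transported
by $x\mapsto\delta_{2^{-k}}(p^{-1}x)$, form a finite set. The values of a mapping
may be normalized here in a way that will be specified. All our uniform estimates
come from finite type and compactness.

We often use the following \emph{locality principle}. Suppose that at each site a
choice or a modification has to be made within a distance $R$ fixed in advance.
Suppose that its admissibility depends only on the data within that distance, and
that it is possible whatever choices of the same kind were made earlier. Then all
choices can be made so that finite type is preserved. To see this, split the
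sites into finitely many $10R$-separated classes. Treat the classes one after
another, and make equal choices for equal local data.

If a continuous mapping has discrete fibres, then connected subsets of a fixed
compact set with small images are small. For a simple mapping of finite type it
follows that paths of bounded length have lifts of bounded $d_\ell$-diameter.

\subsection{Flow systems}
Let $\T$ be the tree formed by $q\ge2$ rays with a common origin $o$. For a
continuous $U:\Heis\to\T$ with $U(0)=o$, put $W=U^{-1}(o)$ and let $\Omega_j$ be
the preimage of the $j$-th open ray. Put $u=\dist(U,o)$,
$u_j=u\chi_{\Omega_j}$ and $\omega(x,r)=\diam U(B(x,r))$.

\begin{definition}
The mapping $U$ is a \emph{flow system} if for each $j$ there is a measure
$\Pp_j$ on curves $\gamma:[0,\infty)\to W\cup\Omega_j$ with $u_j(\gamma(h))=h$
such that the following hold for some constants $C_0,C$.
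\begin{itemize}
\item[(U1)] $0<2\omega(x,r)\le\omega(x,C_0r)\le C\omega(x,r)$ for all $x$ and $r$.
\item[(U2)] $\omega\big(\gamma(h),d(\gamma(h),\gamma(h'))\big)\le C(h'-h)$ for
$h<h'$.
\item[(U3)] For $x\in W\cup\Omega_j$ and $r>0$,
$$\Pp_j\{\gamma\text{ meets }B(x,r)\}\le C\omega(x,r)^3,\qquad
\Pp_j\{\gamma\text{ meets }B(x,C_0r)\}\ge C^{-1}\omega(x,r)^3.$$
\end{itemize}
\end{definition}

The function $s(x)=\sup\{r:\omega(x,r)\le1\}$ is $1$-Lipschitz. We say that $y$ is
\emph{$C$-close} to $x$ if $d(x,y)\le Cs(x)$. By (U1), $s(y)\approx s(x)$ and
$\dist(U(x),U(y))\lesssim1$ in that case. Also $\omega(x,\eps s(x))\to0$
uniformly as $\eps\to0$. By (U2), $\gamma(h')$ is $C$-close to $\gamma(h)$ when
$|h-h'|\le1$.

The target has a similar structure. Fix $A=\{a_1,\dots,a_q\}\subset S^3$ and a
point $b\notin A$. Let $\psi_j$ be a conformal automorphism of $S^3$ with
$\psi_j(b)=0$ and $\psi_j(a_j)=\infty$, normalized so that the closed balls
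$\{|\psi_j|\ge1\}$ are disjoint. Put
$$\lambda_j=\log|\psi_j|,\qquad T_j=\psi_j^{-1}\circ\delta_e\circ\psi_j,
\qquad\text{so that}\quad\lambda_j\circ T_j=\lambda_j+1.$$
Let $\pi:S^3\setminus A\to\T$ send $y$ to the point at height $\lambda_j(y)$ on
the $j$-th ray if $\lambda_j(y)\ge0$, and to $o$ if there is no such $j$. We
measure lengths in $S^3\setminus A$ by a Riemannian metric that is
$T_j$-invariant on each $\{\lambda_j\ge0\}$. The sets $\{\lambda_j\ge h\}$ and
$\{\lambda_j\le h\}$ with $h\ge1$ are called \emph{round balls}.

\begin{theorem}\label{real}
For every flow system $U$ with $q$ rays and every set $A$ of $q$ points there is
a quasimeromorphic mapping $f$ with $f(\Heis)=S^3\setminus A$ such that
$\dist(\pi\circ f,U)$ is bounded.
\end{theorem}

\section{Existence of flow systems}

\begin{theorem}\label{exist}
Flow systems exist for every $q\ge2$.
\end{theorem}

The proof occupies this section.

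\subsection{Domains with a common boundary}

\begin{lemma}\label{wada}
There is a closed set $W\ni0$ whose complement is the disjoint union of open sets
$\Omega_1,\dots,\Omega_q$ with the following properties, where
$\rho=\dist(\cdot,W)$.
\begin{itemize}
\item[(a)] For $\xi\in W$ and $r>0$, each $\Omega_j$ contains a point
$x\in B(\xi,r)$ with $\rho(x)\ge cr$.
\item[(b)] If $x,y\in\Omega_j$ and $d(x,y)\le R\min(\rho(x),\rho(y))$, then
$d_\rho(x,y)\le C(R)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a smooth $\Gamma$-invariant triangulation of $\Heis$ with a vertex at $0$.
Let $D$ be the largest diameter of a tetrahedron. In each tetrahedron $\sigma$
choose $q$ disjoint trees, the $j$-th of which joins an interior point
$x_j(\sigma)$ to the four open faces. Do this invariantly, and so that the trees
match across faces. Let $G_j$ be a thin invariant open regular neighborhood of the
union of the $j$-th trees. Then $\sigma\setminus\bigcup G_j$ is connected and
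contains the edges of $\sigma$. Let $m$ be large. Objects of \emph{level} $k$ are
the images of these objects under $\delta_{m^k}$, and carry the superscript $k$.

Given disjoint open sets $\Omega_j^{k+1}$ with complement $W^{k+1}$, let $\Pi^k$ be
the union of the closed tetrahedra of level $k$ that meet $W^{k+1}$. Put
$$\Omega_j^k=(\Omega_j^{k+1}\setminus\Pi^k)\cup
\big(G_j^k\cap(\intr\Pi^k\cup\Omega_j^{k+1})\big).$$
These sets are open and disjoint, and their complement $W^k$ lies in $\Pi^k$. For
$\sigma\subset\Pi^k$, the set $W^k\cap\sigma$ consists of
$\sigma\setminus\bigcup G_j^k$ and some of the discs in which the $G_j^k$ meet the
faces of $\sigma$. So it is connected and contains the vertices of $\sigma$.

Start at level $N$ with $\Omega_j^N=G_j^N$. For each tetrahedron there are only
finitely many possibilities, so we can let $N\to\infty$ along a subsequence. This
gives sets satisfying the recursion for all $k\in\Z$, with $0\in W^k$.

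The Hausdorff distance between $W^{k}$ and $W^{k-1}$ is at most $Dm^{k-1}$. Hence,
as $k\to-\infty$, the sets $W^k$ converge to a closed set $W$ within distance
$2Dm^{k-1}$ of $W^k$. Let $\Omega_j$ be the union over $k$ of the sets of points of
$\Omega_j^k$ at distance more than $2Dm^{k-1}$ from $W^k$. The $\Omega_j$ are open
and disjoint, and their union is the complement of $W$.

Fix $j$. Call a tetrahedron of level $k$ \emph{good} if it lies in $\Pi^k$ or in
$\Omega_j^{k+1}$. If two good tetrahedra share a face, the tree path between their
points $x_j$ stays at distance $cm^k$ from $W^k$, with $c$ independent of $m$. For
large $m$ it therefore lies in $\Omega_j$ and has $\rho\gtrsim m^k$. This gives
(a). The tetrahedra meeting a connected set are connected through faces. We apply
this remark three times.

First, let $\sigma\subset\Pi^k$. Join $x_j(\sigma)$ to $W^k\cap\sigma$ inside
$G_j^k\cap\sigma$. All tetrahedra of level $k-1$ that meet this path or
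$W^k\cap\sigma$ are good. So $d_\rho(x_j(\sigma),x_j(\sigma'))\le C$ whenever
$\sigma'$ has level $k-1$ and meets $W^k\cap\sigma$. We then call $\sigma$ a parent
of $\sigma'$. Every tetrahedron of $\Pi^{k-1}$ has a parent.

Second, two intersecting tetrahedra of $\Pi^k$ share a vertex, so they are parents
of a common tetrahedron. Two tetrahedra of $\Pi^k$ at distance at most $Rm^k$ have
ancestors that intersect after at most $C(R)$ generations. So their points $x_j$
are at bounded $d_\rho$-distance.

Third, let $x\in\Omega_j$ and $100Dm^k\le\rho(x)<100Dm^{k+1}$. Then
$x\in\Omega_j^{k+1}$. The tetrahedra of level $k$ that meet a shortest path from
$x$ to $W^{k+1}$ are good, and the last one lies in $\Pi^k$. So $x$ is at bounded
$d_\rho$-distance from some $x_j(\sigma)$ with $\sigma\subset\Pi^k$. Together these
three facts give (b).
\end{proof}

The $\Omega_j$ are unbounded domains with boundary $W$. Hence every Kor\'anyi
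sphere centred on $W$ meets $W$. By \cite{LS} there is a doubling measure $\mu$ on
$W$, and the property just noted gives $\mu(B(\xi,Cr))\ge2\mu(B(\xi,r))$ for
$\xi\in W$. Put
$$v(x)=\mu\big(B(x,2\rho(x))\big)^{1/3}.$$
From now on we fix $j$ and work in $\Omega=\Omega_j$ with the scale function
$c\rho$. At each site, real functions are normalized by a power of $2$ comparable
with $v$.

\subsection{A discrete flow}

\begin{lemma}\label{graph}
Let $\mathcal A\subset\Omega$ have boundedly many points in each cell, and let
every point of $\Omega$ be at bounded $d_\rho$-distance from $\mathcal A$. Let
$\kappa>1$. There is a weighted directed graph on $\mathcal A$, of bounded degree
and with edges of bounded $d_\rho$-length, such that:
\begin{itemize}
\item[(a)] each edge $p\to p'$ has $\rho(p')\ge2\rho(p)$, $v(p')\ge\kappa v(p)$ and
weight $\approx v(p)^3$;
\item[(b)] at each vertex the incoming and outgoing weights have equal sums;
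\item[(c)] vertices at bounded distance are joined by undirected paths with
boundedly many edges.
\end{itemize}
\end{lemma}

\begin{proof}
Write $p\prec p'$ if the two inequalities in (a) hold. By Lemma~\ref{wada}, each
$p$ has a successor $p^+\succ p$ at bounded distance. Split $W$ into pieces of
diameter at most $2^{-n}$. Put the $\mu$-mass of each piece at a vertex within
distance $C2^{-n}$ with $\rho\approx2^{-n}$, and let it move from successor to
successor. Mass that reaches $p$ comes from $B(p,C\rho(p))$, so it is at most
$Cv(p)^3$. Letting $n\to\infty$ along a subsequence, we get weights on the edges
$p\to p^+$ that satisfy (b).

The mass of $B(\xi,r)$ passes through boundedly many vertices in $B(\xi,Cr)$ with
$\rho\approx r$. One of them carries at least $c\mu(B(\xi,r))$, and so do all its
successors.

Let $S(p)$ be the set of vertices within distance $R$ of $p$. Here $R$ is so large
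that $p^+\in S(p)$ and that vertices at bounded distance are joined by bounded
chains with steps at most $R$. By the preceding paragraph there is a vertex $p_0$
at bounded distance from $p$ that carries at least $cv(p)^3$ and satisfies
$p_0\prec p'$ for all $p'\in S(p)$. Let $p_1$ be an iterated successor of $p_0$,
at bounded distance, with $p'\prec p_1$ for all these $p'$.

Reroute an amount $c'v(p)^3$ from the successor path between $p_0$ and $p_1$ to
the path $p_0\to p\to p^+\to p_1$, and the same amount to each of the paths
$p_0\to p'\to p_1$. Do this for all $p$. If $c'$ is small, no edge loses more than
half of its weight, and (a)--(c) hold.
\end{proof}

\subsection{The height function}
A smooth horizontal curve is \emph{ascending} for a function $u$ if the derivative
of $u$ along it is positive. Descending curves are defined likewise. Let $N$ be
the matrix of second horizontal derivatives of $u$, so that $\nabla_0u$ has
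derivative $Nz'$ along a horizontal curve with velocity $z'$. A critical point,
that is a zero of $du$, is \emph{hyperbolic} if $\det N<0$ there. A critical point
with indefinite Hessian becomes hyperbolic after composition with a diffeomorphism
supported near it.

\begin{lemma}\label{escape}
Suppose that all critical points of $u$ in a compact set are hyperbolic. There is
a finite family of horizontal curves starting at $0$ with the following property.
Let $x$ be in the compact set, with $r=|\nabla_0u(x)|$ positive and small. Then one
of the curves, dilated by $r$ and translated to $x$, ascends at a rate
$\approx r$ and ends at a point where $|\nabla_0u|>4r$. This is stable under
perturbations of the curve of a fixed small $C^1$-size. The same holds for $-u$.
\end{lemma}

\begin{proof}
As $r\to0$, the functions $r^{-2}(u(x\delta_r(\cdot))-u(x))$ subconverge smoothly
to polynomials with horizontal gradient $\zeta=\zeta_0+Nz$. Here $|\zeta_0|=1$, and
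$N$ is taken at a zero of $\nabla_0u$. By compactness it suffices to find one curve
for each such polynomial.

Let $J$ be the rotation by $\pi/2$. The trace of $NJ$ is $\partial_tu$. If it
vanishes, the point is critical and $\det NJ<0$. So $NJ$ has an eigenvalue with
nonzero real part. Along the curves $z'=\pm J\zeta$ the polynomial is constant and
$\zeta'=\pm NJ\zeta$. Unless $\zeta\in\ker NJ$, one of the two signs gives
$|\zeta|\to\infty$. The kernel does not contain the range of $N$, so we can first
leave the kernel by a short ascending step. Then we follow the level curve until
$|\zeta|>5$, tilting its direction slightly to make it ascending.
\end{proof}

\begin{lemma}\label{arcs}
Let $u$ be a Morse function and $I$ an embedded arc. Let $g$ be a function on $I$
with $g'>0$ that equals $u$ outside an interior subarc $I'$. Assume that $I$
contains no critical point of $u$, except possibly one local extremum. In that
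case assume that $I$ is an axis of a Morse chart there, and that $g>u$ at a
maximum and $g<u$ at a minimum. Then $u$ can be changed in an arbitrarily thin
neighborhood of $I'$ to a Morse function that equals $g$ on $I$ and has only
hyperbolic critical points in this neighborhood. Up to an arbitrarily small error,
its values there lie between those of $u$ and $g$.
\end{lemma}

\begin{proof}
Take coordinates $(\theta,y)\in\R\times\R^2$ with $I\subset\{y=0\}$, extending the
Morse chart if there is one. Put $\varphi(\theta)=g(\theta)-u(\theta,0)$ and
$$u_\eta=u+\chi(|y|/\eta)\varphi(\theta).$$
Here $\chi$ is smooth and nonincreasing, equals $1$ near $0$ and vanishes on
$[1,\infty)$. We require $\chi''\ge-\chi'>0$ wherever $0<\chi\le1-\beta$. The number
$\beta$ is so small that $\partial_\theta u_\eta>0$ where $\chi\ge1-\beta$, for all
small $\eta$.

Suppose that, for a sequence $\eta\to0$, the tube $|y|\le\eta$ contains critical
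points with semidefinite Hessian. At these points $\chi<1-\beta$. The radial and
angular second derivatives in $y$ are
$$\varphi\chi''/\eta^2+O(1)\qquad\text{and}\qquad\varphi\chi'/(\eta|y|)+O(1),$$
and their main terms have opposite signs. Hence $\varphi\chi'=O(\eta^2)$, and the
$y$-gradient of $u_\eta-u$ tends to $0$.

If $\chi$ stays away from $0$, then so does $\chi'$, and $\varphi=O(\eta^2)$. The
diagonal entries of the Hessian are then bounded. So the mixed entry
$\varphi'\chi'/\eta+O(1)$ is bounded too, and $\varphi'\to0$. Thus in all cases
$\chi\varphi'\to0$ along a subsequence, and the points converge to a critical point
of $u$ on $I$. This must be the extremum. But near the extremum the radial
derivatives of $u$ and of $u_\eta-u$ have the same sign, and the first is nonzero
off $I$. This is a contradiction.

So for small $\eta$ all critical points in the tube have indefinite Hessian, and
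none lies on $I$. A small perturbation makes them nondegenerate, and local
diffeomorphisms make them hyperbolic.
\end{proof}

\begin{proposition}\label{height}
There are a smooth function $u\approx v$ on $\Omega$, with only hyperbolic critical
points, and a graph as in Lemma~\ref{graph} whose edges are realized by ascending
arcs. These data, apart from the weights, have finite type. Each point with
$\nabla_0u\ne0$ is joined to a vertex by an ascending curve, and to a vertex by a
descending curve, both of bounded $d_\rho$-diameter.
\end{proposition}

\begin{proof}
All choices are made by the locality principle. Round $v$ to a power of $2$ at each
site and interpolate by a partition of unity. Perturb the result to a Morse
function whose saddles are hyperbolic. Through each local extremum draw an arc from
a point with a much smaller value to a point with a much larger one, and apply
Lemma~\ref{arcs}. We get a function $u_1\approx v$ with only hyperbolic critical
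points.

Put $e=\rho|\nabla_0u_1|/u_1$. By Lemma~\ref{escape}, every point with $e>0$ can
ascend, and can descend, into a set $\{e\ge c\}$. The set of points that can ascend
to a given point is open, by (F2). By compactness there is therefore a set
$\mathcal A\subset\{e>0\}$ of finite type such that each point of $\{e\ge c\}$ can
ascend to $\mathcal A$, and descend to $\mathcal A$, within bounded distance. The
same then holds for all points with $e>0$.

Apply Lemma~\ref{graph} with $\kappa$ so large that $u_1$ increases along each edge.
Realize the edges by embedded horizontal arcs that avoid the critical points, are
disjoint except at their ends, and ascend for $u_1$ near their ends. On each arc
choose an increasing function $g$ and a middle part $I'$ as in Lemma~\ref{arcs}. Let
$\mathcal N'\Subset\mathcal N$ be neighborhoods of the union of the middle parts,
with components of bounded $d_\rho$-diameter and containing no vertices.

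By Lemma~\ref{escape}, points outside $\mathcal N$ with $e>0$ can ascend and descend,
without entering $\mathcal N'$, into a set $F=\{e\ge c'\}\setminus\mathcal N'$. By (F2),
the curves from points of $F$ to $\mathcal A$ can be made to avoid the middle parts.
By compactness they can be kept at a definite distance from them. Now apply
Lemma~\ref{arcs} in tubes inside $\mathcal N'$ that are thinner than this distance,
and call the result $u$.

The last assertion holds for points outside $\mathcal N$, since their curves lie where
$u=u_1$. From any point of $\mathcal N$ with $\nabla_0u\ne0$, Lemma~\ref{escape} lets us
increase $u$ by a definite amount along an ascending curve. Repeating this we leave
the component of $\mathcal N$, and then we continue as before. Descending curves are
treated in the same way.
\end{proof}

\subsection{The curves}
Let $u_j$ be the function $u$ of Proposition~\ref{height} for $\Omega_j$, extended by
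zero. These functions define a continuous mapping $U:\Heis\to\T$. Now put
$e=\rho|\nabla_0u|/u$. At the zeros of $\nabla_0u$ the matrix $N$ does not vanish. So
Taylor's formula, finite type and Lemma~\ref{wada}(a) give
\begin{equation}\label{osc}
\omega(x,r)\approx
\begin{cases}
v(x)\big(e(x)\,r/\rho(x)+r^2/\rho(x)^2\big),& r\le\rho(x),\\
\mu(B(x,2r))^{1/3},& r\ge\rho(x).
\end{cases}
\end{equation}
This proves (U1).

Choose balls $Q=B(x_Q,r_Q)$ with $r_Q=c\rho(x_Q)e(x_Q)$ and $c$ small. We take them
with bounded overlap and so that the balls of half the radius cover $\{e>0\}$. We
include a ball centred at each vertex. Call these balls \emph{nodes}, and put
$\omega_Q=\omega(x_Q,r_Q)\approx v\,e^2$.

Consider an ascending curve that runs from a node $Q$ to a node $Q'$ and is one of
the following: an edge of the graph, a curve from Lemma~\ref{escape}, or a curve
between a vertex and a node with $e\gtrsim1$. After rescaling, these curves can be
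taken from a finite list. Translate the curve to start at $0$. By (F2) it belongs to
a smooth family of horizontal curves $\gamma_p$, parametrized by $[0,1]$, which run
from $0$ to $p$ and agree on $[0,\frac12]$. If $c$ is small, the curve
$x\gamma_{x^{-1}y}$ is ascending for all $x\in Q$ and $y\in Q'$.

Taking $x$ and $y$ independent and uniformly distributed, we get a random curve,
which we call a \emph{link}. It has length $\approx r_Q\approx r_{Q'}$, and
$|\nabla_0u|$ and the rate of ascent along it are $\approx\omega_Q/r_Q$. Right
translations preserve volume. So the position at any fixed time has density
$\lesssim r_Q^{-4}$, and at small times it is uniformly distributed on a right
translate of $Q$.

Through each node $Q$ we form a \emph{route} of links from a vertex to a vertex.
Forwards from $Q$ we use Lemma~\ref{escape}, at least doubling $e$ at each step,
until $e\gtrsim1$, and then one link to a vertex. Backwards we do the same with
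descending curves. At the end we add boundedly many edges of the graph, so that $\rho$
at the last vertex is at least twice $\rho$ at the first. The route gets the weight
$c'\omega_Q^3$.

A route through a node $Q'$ belongs to a node $Q\subset B(x_{Q'},Cr_{Q'})$ with
$r_Q\lesssim r_{Q'}$. There are $\lesssim2^{4i}$ such nodes with
$r_Q\approx2^{-i}r_{Q'}$, and they have $\omega_Q\approx4^{-i}\omega_{Q'}$. Hence the
routes through $Q'$ have total weight $\approx c'\omega_{Q'}^3$.

We regard the routes as new edges. To restore Lemma~\ref{graph}(b), we send the weight
of each route back along an undirected path given by Lemma~\ref{graph}(c). For small
$c'$ this changes the old weights by less than one half.

Such weights define a measure on two-sided infinite paths: at each vertex, choose the
next edge, and the preceding one, with probability proportional to its weight. Choose
an independent uniform point in each node visited, and join these points by the curves
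of the links. Along the resulting curve $\rho$ at least doubles from edge to edge. So
the curve tends backwards to a point of $W$, and it can be parametrized by the value
of $u$. This defines $\Pp_j$. The curves through a node $Q$ have measure
$\approx\omega_Q^3$.

The lengths of the links in a route first decrease and then increase geometrically,
and the lengths of successive edges increase geometrically. So every subarc of length
$l$ contains a piece of a single link of length $\gtrsim l$. By \eqref{osc}, $u$
increases along this piece by at least $c\,\omega(\cdot,l)$. This proves (U2).

For (U3) there are three cases.

If $r\gtrsim\rho(x)$, each curve meeting $B(x,r)$ passes through one of boundedly many
vertices in $B(x,Cr)$ with $\rho\approx r$. There is at least one such vertex, and each
carries measure $\approx\mu(B(x,Cr))\approx\omega(x,r)^3$.

If $\rho(x)e(x)\lesssim r\ll\rho(x)$, the same argument applies to the nodes of radius
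$\approx r$ in $B(x,Cr)$.

Finally let $r\ll r_Q$, where $x$ lies in the half of the node $Q$. The links that can
meet $B(x,r)$ have total weight $\lesssim\omega_Q^3$. A curve meeting $B(x,r)$ spends
time $\approx r/r_Q$ in $B(x,2r)$. By the density bounds, a link meets $B(x,r)$ with
probability $\lesssim(r/r_Q)^3$, and a link leaving $Q$ does so with probability
$\gtrsim(r/r_Q)^3$. Since $\omega_Qr/r_Q\approx\omega(x,r)$, (U3) follows.
Theorem~\ref{exist} is proved.

\section{Mappings of Latt\`es type with variable scale}

\begin{lemma}\label{lattes}
There are simple mappings $\wp:\Heis\to S^3$ and $\Lambda:S^3\to S^3$ such that $\wp$ is
$\Gamma$-invariant, $\wp\circ\delta_2=\Lambda\circ\wp$, and $B_\Lambda$ is disjoint from
the link $P_0=\wp(B_\wp)$.
\end{lemma}

\begin{proof}
Let $\widetilde\Gamma$ be generated by $\Gamma$ and $(z,t)\mapsto(-z,t)$. A nontrivial
stabilizer in $\widetilde\Gamma$ is generated by a half turn about a vertical line. We
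use $w$ as a chart of the quotient near these lines. Then
$\widetilde\Gamma\backslash\Heis$ is a smooth manifold, $\alpha$ descends to a smooth
form on it, and the projection $\wp$ is simple.

Vertical translations make the quotient a principal $\R/\Z$-bundle over the sphere
$\mathbb C/((\sqrt2\Z)^2\rtimes\{\pm1\})$. The form $\alpha$ is a connection whose
curvature is an area form of total area $1$. By Moser's theorem the quotient is the
Hopf bundle with its standard contact structure.

Since $\delta_2\widetilde\Gamma\delta_2^{-1}\subset\widetilde\Gamma$, the dilation induces
a mapping $\Lambda$. In our charts it is a dilation near $P_0$, because $w$ commutes with
dilations. Elsewhere it is a contactomorphism or $w\circ\delta_2$.
\end{proof}

A finite sequence of mappings of $S^3$ is an \emph{$\eta$-chain} if consecutive terms
agree outside a compact subset of an open set whose components have diameter at most
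$\eta$.

\begin{lemma}\label{chain}
Let $\eta>0$.
\begin{itemize}
\item[(a)] The ends of a contact isotopy of $S^3$ are joined by an $\eta$-chain of
contactomorphisms that stays arbitrarily close to the isotopy.
\item[(b)] There is an $\eta$-chain $\Lambda_0=\id,\dots,\Lambda_N=\Lambda$ of simple
mappings such that every $\Lambda_i\circ\wp$ is simple.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Split the isotopy into short time intervals. On each of them multiply the
Hamiltonian by the partial sums of a fine partition of unity. The flows for two
consecutive partial sums differ only on a small set.

(b) It suffices to keep the branch sets away from $P_0$. By (F1) we can write
$\Lambda=\psi\circ\beta$, where $\psi$ is the end of a contact isotopy and $\beta$ is the
identity on some ball. Take a ball $V$ of diameter less than $\eta$ whose closure misses
$P_0$. Let $\varphi$ be a conformal automorphism that maps $S^3\setminus V$ into the first
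ball. Then $\beta'=\varphi^{-1}\beta\varphi$ is the identity outside $V$. Our first step
goes from $\id$ to $\beta'$.

Next we pass through mappings $\beta'\circ\tau_i$, where $(\tau_i)$ is a chain from $\id$ to
$\varphi^{-1}$. We need $\tau_i(P_0)\cap B_{\beta'}=\emptyset$. This holds at both ends. Two
curves in $S^3$ are disjoint after a generic unitary rotation. So we compose all $\tau_i$
with one small generic rotation and reconnect the two ends using (a).

We have now reached $\varphi^{-1}\beta$. Finally we compose $\beta$ on the left with a
sufficiently fine chain from $\varphi^{-1}$ to $\psi$. This does not change the branch set
$B_\Lambda$.
\end{proof}

\begin{lemma}\label{patch}
Let $g_k$, $k\in\Z$, be simple mappings of $\Heis$, with $g_k=g_{k-1}$ outside a closed subset
of an open set $V_k$. Let $h$ be a continuous function whose oscillation is at most $\frac12$ on
each component of $V_k$ that meets $\{k-1\le h\le k\}$. Then there is a simple mapping $g$ that
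coincides near each point $x$ with some $g_k$, where $|k-h(x)|\le1$.
\end{lemma}

\begin{proof}
Call a component of $V_k$ active if $\sup h\ge k$ on it. On $\{k-1\le h<k\}$ put $g=g_k$ on the
active components of $V_k$, and $g=g_{k-1}$ elsewhere. Near a point with $k-1<h<k$ the mapping
$g$ agrees with one of these two mappings. Let $h(x)=k$. If $x\in V_k$, its component is active.
If not, then $g_{k-1}=g_k$ near $x$. No active component of $V_{k+1}$ contains points near $x$
with $h\ge k$. Hence $g=g_k$ near $x$.
\end{proof}

\begin{proposition}\label{back}
For every scale function $\ell$ on $\Heis$ with sufficiently small Lipschitz constant there is a
simple mapping $g:\Heis\to S^3$ of finite type. Its rescaled restrictions to the cells belong to a
finite list independent of $\ell$. Its branch values lie in a finite union $\mathcal C$ of closed
curves, also independent of $\ell$.
\end{proposition}

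\begin{proof}
Fix $\eta$ so small that the $\wp$-preimages of sets of diameter $\eta$ have components of bounded
diameter. Put $g_{kN+i}=\Lambda_i\circ\wp\circ\delta_{2^k}$ for $0\le i\le N$. This is consistent, by
Lemma~\ref{lattes}. The components of the corresponding sets $V_{kN+i}$ have diameter
$\lesssim2^{-k}$. So Lemma~\ref{patch} applies with $h=-N\log_2\ell$. On a given cell the result is
determined by finitely many choices of active components.
\end{proof}

\section{Auxiliary statements for the proofs of the main theorems}

Fix a flow system $U$ and the set $A$. We proceed in four steps.
\begin{itemize}
\item[1.] We construct a simple mapping $f_0$ that follows $U$ outside small balls.
\item[2.] We match the unwanted preimages of $A$ with preimages of $b$.
\item[3.] For each matched pair we find a knot that covers an arc twice.
\item[4.] We remove the pair by a surgery along this knot.
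\end{itemize}
The constants are chosen in the following order. The constant $K$ of Lemma~\ref{match} depends only
on the flow system, and $L$ of Lemma~\ref{caps} depends only on $A$ and $b$. We put
$$H=3K+2L+20,\qquad M=100H.$$
Then we choose $\eps$ small, $N_0$ large and $\eps'$ small. The scale function is
$$\ell=\eps\min\big(s,\ \eps's+\dist(\cdot,W)\big).$$
It equals $\eps s$ where $u>1$. For any $R$ depending on $M$ and $L$, we may assume that $U$ varies by
at most $1$ on each $d_\ell$-ball of radius $R$. This requires only that $\eps$ be small.

\subsection{The twisted mapping}
Let $g$ be given by Proposition~\ref{back}. For each $j$ take an $\eta$-chain of contactomorphisms
$\tau_{j,0}=\id,\dots,\tau_{j,N}=T_j$, with a new $N$. Here $\eta$ is so small that the $g$-preimages
of sets of diameter $\eta$ have components of $d_\ell$-diameter at most $1$. After composing $g$ with a
generic rotation, we may assume that
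\begin{equation}\label{generic}
T_j^n\tau_{j,i}(\mathcal C)\cap(A\cup\{b\})=\emptyset\qquad\text{for all }j,\ i,\ n.
\end{equation}
For each $j$ apply Lemma~\ref{patch} with $h=N(u_j-2)$ to the mappings $g_k=g$ for $k\le0$ and
$g_{nN+i}=T_j^n\tau_{j,i}g$ for $n\ge0$.

We obtain a simple mapping $f_0$. It equals $g$ where $u\le1$. Near a point of $\Omega_j$ it equals some
$T_j^n\tau_{j,i}g$ with $|n-u_j|\le4$. From now on, values at a site in $\Omega_j$ are normalized by
$T_j^{-\lfloor u_j\rfloor}$. Then $f_0$ has finite type, and its restrictions to cells come from a list
independent of $\eps$ and $\eps'$. In particular, paths of length $l$ in $S^3\setminus A$ have lifts of
$d_\ell$-diameter at most $C(l)$, independently of $\eps$ and $\eps'$.

\begin{lemma}\label{caps}
There is $L$ with the following property. Let $O$ be a round ball with $f_0(x)\in O$ and
$\dist(\pi(O\setminus A),U(x))\ge L$. Then the component of $f_0^{-1}(O)$ containing $x$ has
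$d_\ell$-diameter at most $1$ and is mapped diffeomorphically onto $O$.
\end{lemma}

\begin{proof}
Choose $j$ with $x\in W\cup\Omega_j$, and let $|n-u_j(x)|\le5$, $n\ge0$. If $O=\{\lambda_j\ge h\}$, then
$T_j^{-n}O$ is close to $a_j$ for large $L$. If $O=\{\lambda_j\le h\}$, it is close to $b$. Otherwise
$O=\{\lambda_i\ge h\}$ with $i\ne j$. Then $T_j^{-n}O$ is close to $b$ if $n$ exceeds some fixed $n_*$. For
$n\le n_*$ and large $L$, it is close to one of the finitely many points $T_j^{-n}a_i$.

By \eqref{generic}, $O$ contains no branch value of the restriction of $f_0$ to the unit $d_\ell$-ball about
$x$. The component is small because $T_j^{-n}O$ is small. So it is an unbranched covering of the ball $O$.
\end{proof}

We call these components \emph{caps}. We take $L$ larger than necessary by $2$, so that caps keep away from
the branch set.

Call $x$ \emph{balanced} if $\dist(\pi f_0(x),U(x))\le2L+2$. Any other point lies inside a cap over a round
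ball at distance between $L$ and $2L+1$ from $U(x)$. The boundary of this cap is a sphere of balanced points.
Going around such caps, we can move any path with balanced ends by at most $1$ so that
\begin{equation}\label{body}
\dist(\pi\circ f_0,U)\le2L+4
\end{equation}
along it.

We call the $b$-points of $f_0$ \emph{zeros}, and its $a_j$-points \emph{poles of index $j$}. Fix a path from
$b$ to $a_j$ that avoids the branch values and the sets $\{\lambda_i\ge0\}$, $i\ne j$. We require that, once it
has entered $\{\lambda_j\ge0\}$, its speed with respect to $\lambda_j$ is bounded. A lift of this path consists of
at most two parts lying in caps and one part whose image has bounded length. So lifting gives a bijection
$\iota_j$ from the zeros onto the poles of index $j$, with displacement at most $C$ in $d_\ell$. In the same way,
every $d_\ell$-ball of radius $C$ contains a zero. These constants do not depend on $\eps$ or $\eps'$.

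Applying the last fact at the distances $2^{-i}s(\xi)$ from a point $\xi\in W$, we see that
\begin{equation}\label{many}
B(\xi,s(\xi))\text{ contains at least }c\log(1/\eps')\text{ zeros.}
\end{equation}

\subsection{Matching zeros and poles}
Let $Z_j$ be the set of zeros with $u_j\ge20M$, and let $Z_0$ be the set of all remaining zeros. Choose a maximal
family of points $\xi_i\in W$ with disjoint balls $B(\xi_i,s(\xi_i))$. A set $S\subset Z_0$ is \emph{abundant} if it
has at least $N_0$ points in each of these balls. By \eqref{many}, $Z_0$ is abundant when $\eps'$ is small.

A path from $x$ to $x'$ is \emph{$K$-monotone} if its image under $U$ stays within distance $K$ of a monotone
parametrization of the geodesic $[U(x),U(x')]$.

\begin{lemma}\label{match}
There is $K$, depending only on the flow system, with the following property. If $N_0$ is large in terms of $M$ and
$\eps$, and $S_j\subset Z_0$ is abundant, then there is a bijection $\Phi_j:S_j\cup Z_j\to Z_j$ such that
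$u_j(\Phi_jz)\ge u_j(z)+10M$. Moreover, $z$ and $\Phi_jz$ are joined by a $K$-monotone path of bounded
$d_\ell$-diameter.
\end{lemma}

\begin{proof}
Let $z\in S_j$. If $z\in W\cup\Omega_j$, put $x_z=z$. If $z\in\Omega_i$ with $i\ne j$, use (U3) to find a curve of
$\Pp_i$ that passes $C$-close to $z$, and let $x_z\in W$ be its initial point. Let $\Pp^z$ be the restriction of $\Pp_j$ to
the curves that pass $C_1$-close to $x_z$, normalized to be a probability measure. By (U3) the normalizing factor is
$\approx1$. We take $C_1$, depending only on the flow system, so large that each curve is counted for at least $N_0$
points $z$ with $u(z)\le1$. Each curve is counted for boundedly many $z$ in all, because $u<20M$ on $S_j$.

Say that a triple $(z,\gamma,n)$, where $n\in\mathbb N$, \emph{sees} $z'\in Z_j$ if $z'$ is $C_2$-close to $\gamma(n)$ and
$u_j(z')\ge u_j(z)+10M$. Put
$$m(z')=\sum_{z\in S_j}\int\#\{n:(z,\gamma,n)\text{ sees }z'\}\,d\Pp^z(\gamma).$$
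For a suitable $C_2$, conditions (U2) and (U3) give $cN_0\le m(z')\le C'$. Here $c$ depends only on the flow system, while
$C'$ may depend on all the parameters. A triple sees at most $C\eps^{-4}$ zeros. It sees at least one if $n\ge30M+1$.

Fix $z$ and $\gamma$. List the pairs $(n,z')$ that are seen in order of increasing $n$, and represent them by consecutive
intervals in $[0,\infty)$ of lengths $1/m(z')$. The pairs with a given $n$ occupy total length at most $C\eps^{-4}/N_0$. For
$n\ge30M+1$ they occupy length at least $1/C'$. Choose $\theta\in[0,1)$ uniformly at random, and let $z_1,z_2,\dots$ be the zeros
whose intervals contain $\theta,\theta+1,\dots$. Put $z_0=z$.

Consecutive values of $n$ then differ by a bounded amount. For large $N_0$ they differ by so much that
$u_j(z_{i+1})\ge u_j(z_i)+10M$. Each $z_i$ is joined to $z_{i+1}$ by pieces of curves of the flow system and at most three geodesics
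between $C$-close points. This path is $K$-monotone, with $K$ depending only on the flow system, and it has bounded diameter.

Consider the expected number of occurrences of a given pair as $(z_i,z_{i+1})$, summed over $z\in S_j$. A pair $(n,z')$ is selected
with probability $1/m(z')$. So each $z'\in Z_j$ is selected once on average, and these numbers form a doubly stochastic matrix indexed
by $(S_j\cup Z_j)\times Z_j$. Its support is a locally finite bipartite graph that satisfies Hall's condition on both sides. Hence it
contains a perfect matching.
\end{proof}

Fix abundant sets $S_1,\dots,S_q$. For $z\in S_j\cup Z_j$ we call $p=\iota_j(z)$ and $z'=\Phi_j(z)$ a \emph{matched pair}, and we put
$h_p=\lfloor u_j(z')\rfloor-M$. Let $D_p$ be the cap over $\{\lambda_j\ge h_p\}$ that contains $p$. Let $D_{z'}$ be the cap over
$\{\lambda_j\le h_p\}$ that contains $z'$. We call these the \emph{removed balls}. They satisfy
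\begin{equation}\label{removed}
\lambda_j\circ f_0\ge u_j+8M\ \text{ on }D_p,\qquad
\lambda_j\circ f_0\le u_j-M+1\ \text{ on }D_{z'}.
\end{equation}

If two caps with nested images meet, one contains the other. For $i\ne j$, the only pole of index $i$ in $D_{z'}$ is $\iota_i(z')$, and it is
not matched. Together with \eqref{removed}, this shows that the removed balls are pairwise disjoint. Let $G$ be the complement of their
union. The zeros in $G$ form the set $Z_0$. The poles of index $j$ in $G$ form the set $\iota_j(Z_0\setminus S_j)$.

For a matched pair, $f_0$ maps $\partial D_p$ and $\partial D_{z'}$ onto the same sphere $\{\lambda_j=h_p\}$. It maps their outer collars to
opposite sides of this sphere. Deleting the interiors of the two balls and identifying boundary points with equal images is therefore a
contact connected sum of $\Heis$ with itself. The mapping $f_0$ descends to a simple mapping of the result.

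\subsection{Double paths}
We first make $f_0$ injective on the part of $B_{f_0}$ in any $d_\ell$-ball of radius $R$. Here $R$ is much larger than the bound in
Lemma~\ref{match} and the constants $C(l)$ used below.

Cover $B_{f_0}$ by short arcs, each lying in a small neighborhood that is mapped two-to-one onto a ball. On such a neighborhood, compose $f_0$
with a compactly supported contactomorphism of the ball. By (F1) and general position, we can move the image of the arc off the images of the
other branch points within distance $2R$. We make each perturbation so small that it preserves the separations already achieved. By the locality
principle finite type is preserved. The caps, the poles, the sets $Z_j$ and the estimates above are not affected. Keeping the branch values
away from $b$, we may make the perturbations off $Z_0$ as well.

A \emph{double path} is a pair of paths $c_1,c_2$ with $f_0\circ c_1=f_0\circ c_2$ and with values in $S^3\setminus A$. We require that the two
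paths avoid $B_{f_0}$ and that $c_1(\theta)\ne c_2(\theta)$, except that they may start or end at a common branch point. A pair of points is
\emph{rooted} if it is the end of a double path in $G$ that starts at a branch point. Below, all paths and points are taken in general position with
respect to the branch values. All double paths constructed lie within bounded distance of the given path $\Xi$.

\begin{lemma}\label{local}
Let $x_1\ne x_2$ and $f_0(x_1)=f_0(x_2)=y$. Suppose that $x_1$ and $x_2$ are joined by a path $\Xi$, of diameter much less than $R$, along which $U$
and $\pi\circ f_0$ stay within distance $10H$ of one point of $\T$. Then $(x_1,x_2)$ is rooted.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the $\pi$-preimage of the closed ball of radius $10H+1$ about that point. It is compact and simply connected. Up to the action of the
$T_j$, it belongs to a compact family. So there are $l,l'$, depending only on $H$ and the target, with two properties. Any two points of $\mathcal Y$ are joined
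in $\mathcal Y$ by a path of length at most $l$. Two paths of length at most $l+1$ with the same ends are homotopic in $\mathcal Y$ through paths of length at
most $l'$.

All lifts below stay in a neighborhood of $\Xi$ of radius $C(l')$. By the choice of $\eps$, we have $\dist(\pi\circ f_0,U)\le20H+2$ along them. So they lie
in $G$, by \eqref{removed}.

Let $F$ be the finite set of $y$-points near $\Xi$ that are reached by lifts, starting on $\Xi$, of paths of length at most $l'$. Join two points of $F$ by an
edge if some path in $\mathcal Y$ of length at most $l'$ from $y$ has lifts from these two points that end at a common branch point. Consider the loop that
follows this path, encircles the branch value, and returns. Since $f_0$ is injective on the branch set in the region concerned, lifting the loop exchanges the
two points and fixes all other points of $F$.

For $x\in\Xi$, lift from $x$ a path of length at most $l+1$ from $f_0(x)$ to $y$. During a generic homotopy of this path, the end of the lift changes finitely
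many times, each time along an edge. So the component of the graph in which the lift ends depends only on $x$. It is locally constant along $\Xi$. Hence $x_1$
and $x_2$ lie in one component.

The transpositions along the edges of a connected graph generate the full symmetric group of its vertices. The two ends of an edge form a rooted pair. A product
of our loops takes this pair to $(x_1,x_2)$.
\end{proof}

For a pole $p$ of index $j$, choose a round ball $O_p\ni a_j$ at distance between $L$ and $2L+1$ from $U(p)$. Let $C_p$ be the cap over $O_p$ containing $p$.

\begin{lemma}\label{anchor}
Let $p$ be a pole of index $j$ that lies in no ball $D_{z'}$. Let $\Xi$ be a $(3K+5)$-monotone path, of diameter much less than $R$, from $p$ to a balanced point
$x$ with $u_j(x)\ge u_j(p)+10H$. If $p$ is matched, assume also that $u_j(x)\le h_p-5H$. Then $f_0(x)=f_0(x_1)$ for a unique $x_1\in C_p$, and $(x_1,x)$ is rooted.
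\end{lemma}

\begin{proof}
Modify $\Xi$ so that it starts on $\partial C_p$ and satisfies \eqref{body}. It then lies in $G$. Both $U$ and $\pi\circ f_0$ follow the geodesic $[U(p),U(x)]$ along it
with error at most $H$. Split the path at a time when the point on the geodesic is at distance $5H$ from $U(p)$.

The image of the second part lies in the interior of $O_p$, so it lifts to $C_p$. We check that this lift lies in $G$. By \eqref{removed}, a removed ball that meets
$C_p$ has its image inside $O_p$, and so it lies in $C_p$. If its image contains $a_j$, then it contains $p$ and equals $D_p$. This ball is avoided because $\lambda_j<h_p$
on our path. Otherwise it is a ball $D_{p'}$ of an index $i\ne j$. Such a ball is avoided because $\lambda_i\le u_i(p)+H$ on our path.

The second part and its lift never meet, since the values of $U$ on them differ by more than $1$. So they form a double path in $G$ that ends at $(x_1,x)$. Its two initial
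points are joined by a path in $C_p$ followed by the first part of $\Xi$. We can choose this path so that $U$ and $\pi\circ f_0$ stay within $7H$ of $U(p)$. By
Lemma~\ref{local} the initial pair is rooted.
\end{proof}

\begin{lemma}\label{knot}
Let $(p,z')$ be a matched pair, and glue $\partial D_p$ to $\partial D_{z'}$. In the glued manifold there is a horizontal knot $c$, within bounded distance of $p$, with the
following properties. It crosses the glued sphere once, transversally, and otherwise lies in $G$. It is the union of a double path that starts and ends at branch points. Its
image is an embedded arc in $S^3\setminus A$. The knot can be made to avoid finitely many given curves.
\end{lemma}

\begin{proof}
Let $j$ be the index of $p$, and let $\Xi$ be the path from $p$ to $z'$ given by Lemma~\ref{match}. Choose a balanced point $x$ within distance $1$ of a point of $\Xi$ at which
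$u_j=h_p-11H$. By Lemma~\ref{anchor}, $(x_1,x)$ is rooted for some $x_1\in C_p$.

Let $x^*$ be a point on the boundary of the cap over $\{\lambda_j\le u_j(z')-L\}$ that contains $z'$. It is balanced. Join $f_0(x)$ to $f_0(x^*)$ by a path of length at most $C(M)$
along which $\lambda_j$ strictly increases.

The lift of this path from $x_1$ runs in $C_p$ up to $\partial D_p$. It crosses the glued sphere once and continues in the cap of $z'$ to $x^*$. As in Lemma~\ref{anchor}, it meets
no other removed ball.

Along the lift from $x$, the mapping $U$ varies by at most $1$. So $-H\le\lambda_j\circ f_0-u_j\le2M$ on this lift, and it lies in $G$ by \eqref{removed}. It ends at a point $x_2$ where
$\lambda_j\circ f_0-u_j\ge M$. Hence $x_2\in C_{p'}$ for a pole $p'$ of index $j$ with $|u_j(p')-h_p+11H|\le3$. This pole lies in no ball of the form $D_{z''}$. If it is matched, then
$$h_{p'}\ge u_j(p')+8M\ge u_j(x^*)+5H.$$
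The final part of $\Xi$ gives a $(3K+5)$-monotone path from $p'$ to $x^*$. By Lemma~\ref{anchor}, now applied to $p'$, the pair $(x_2,x^*)$ is rooted.

Concatenating the three double paths, we get a double path from a branch point to a branch point that crosses the glued sphere once. Its lifts persist under small perturbations of
its image. By (F2) we can make the image an embedded horizontal arc that avoids the images of the given curves. We can also keep the crossing transversal and make the arc radial in the
charts of $w$ at its two ends. The two lifts then form a smooth horizontal knot.
\end{proof}

By the locality principle we choose these knots for all matched pairs so that they are pairwise disjoint and have finite type. The part of $c$ outside the glued sphere is an arc from
$\partial D_p$ to $\partial D_{z'}$. So a thin regular neighborhood $\mathcal B$ of the union of this arc and the two balls is a smooth ball in $\Heis$. We take the balls $\mathcal B$ pairwise
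disjoint and of finite type, with no poles in $\mathcal B\cap G$.

\subsection{Cancellation}
Let $\mathcal B^\#$ be obtained from $\mathcal B$ by deleting the interiors of $D_p$ and $D_{z'}$ and gluing their boundaries.

\begin{lemma}\label{cancel}
There are a contact ball $\mathcal B'$, a simple mapping $f':\mathcal B'\to S^3$ and a contactomorphism $\Theta:\mathcal B\to\mathcal B'$ such that $f'\circ\Theta=f_0$ on $\partial\mathcal B$. The
mapping $f'$ takes each value as many times, counted with multiplicity, as $f_0$ does on $\mathcal B^\#$.
\end{lemma}

\begin{proof}
Let $I=f_0(c)$. Near $I$ choose a contact form that equals $\alpha$ in the charts at the two ends. Choose a disc $\Sigma\supset I$ transverse to its Reeb field and equal to $\{t=0\}$ in these charts.
Flowing $\Sigma$ along the Reeb field gives a neighborhood $\Sigma\times(-\eta,\eta)$ with the form $dt+\beta$, where $d\beta$ is an area form.

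Take coordinates on $\Sigma$ with $d\beta=dx\wedge dy$ and $I=[-1,1]\times\{0\}$. Near the ends we make them agree with the chart coordinates up to rigid motions. Then $\beta=-y\,dx+dF$, where $F=0$ on
the $x$-axis. If the neighborhood is small, the component of its preimage containing $c$ is $\widetilde\Sigma\times(-\eta,\eta)\subset\mathcal B^\#$. Here $\widetilde\Sigma$ is an annulus with core $c$, and $f_0$ is
the product of a double branched covering $\widetilde\Sigma\to\Sigma$ and the identity.

Let $\varphi_\theta$, $0\le\theta\le1$, be a compactly supported area-preserving isotopy of a rectangle about $I$. We choose it so that $\varphi_1$ is a positive half twist that equals $-\id$ near $I$. Conjugate it by
$(x,y)\mapsto(x,\kappa y)$ with $\kappa$ small. Then $\varphi_\theta^*\beta-\beta=dF_\theta$, where $F_\theta$ has compact support and is $O(\kappa)$. The mappings
$$(\zeta,t)\mapsto(\varphi_\theta(\zeta),t-F_\theta(\zeta))$$
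preserve $dt+\beta$ and change $t$ very little. By (F1) there is a compactly supported contactomorphism $\Psi$ of $\Sigma\times(-\eta,\eta)$ that agrees near $\Sigma\times\{0\}$ with the mapping for $\theta=1$.

This last mapping lifts to a contactomorphism $\tau$ of $\widetilde\Sigma\times\R$ that covers a positive Dehn twist. The lift is smooth along the branch lines, because there $\varphi_1$ is a rigid motion in the charts and $F_1$ is
locally constant.

Replace $\widetilde\Sigma\times(-\eta,\eta)$ by the disjoint union of its part below $\widetilde\Sigma\times\{0\}$ and its part above $\tau(\widetilde\Sigma\times\{0\})$, glued by $\tau$. By (F5) this is Legendrian surgery on $c$. Call the
result $\mathcal B'$. Put $f'=\Psi^{-1}\circ f_0$ on the upper part and $f'=f_0$ elsewhere. Since $f_0\circ\tau=\Psi\circ f_0$ near $\widetilde\Sigma\times\{0\}$, the mapping $f'$ is well defined and simple. It still covers
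$\Sigma\times(-\eta,\eta)$ twice on the modified piece, so multiplicities are unchanged.

The manifold $\mathcal B^\#$ is $S^1\times S^2$ with a ball deleted, and $c$ is the circle $S^1\times\{\mathrm{pt}\}$. Any integral surgery on this circle gives $S^3$. So $\mathcal B'$ is a ball. It is contained in the manifold obtained
from the standard $S^3$ by a contact connected sum with itself and a Legendrian surgery. By (F3) it is tight. The identity near the boundary extends to a diffeomorphism $\mathcal B\to\mathcal B'$, and (F4) turns this into the required $\Theta$.
\end{proof}

Define $f=f'\circ\Theta$ on each ball $\mathcal B$ and $f=f_0$ elsewhere, making equal choices for equal local data. The mapping $f$ is a simple mapping composed with a piecewise smooth contact homeomorphism. So it is open, discrete and
sense-preserving, and its horizontal differential is locally bounded and locally uniformly nondegenerate almost everywhere.

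Moreover, $f$ has finite type. The similarities of the source and the mappings $T_j^n$ used in the normalization are conformal. Hence the distortion of $f$ is bounded on $\Heis$. We have proved the following.

\begin{proposition}\label{final}
For any abundant sets $S_1,\dots,S_q$, the mapping $f$ is quasimeromorphic and has finite type. Its $a_j$-points are the points of $\iota_j(Z_0\setminus S_j)$. Its $b$-points, counted with multiplicity, correspond to the points of $Z_0$ with bounded
$d_\ell$-displacement. It takes every value that $f_0$ takes on $G$.
\end{proposition}

\section{Proof of Theorem~\ref{T1}}

We first prove Theorem~\ref{real}. Take $S_j=Z_0$ for all $j$. Then $f$ omits $A$. By finite type, $\dist(\pi\circ f,U)$ is bounded.

Let $y\notin A$. The mapping $U$ is surjective, by (U3). So there is a balanced point $x$ with $\dist(U(x),\pi(y))\le1$. Join $f_0(x)$ to $y$ by a path of length at most $C(H)$ on which $\pi$ stays within $H$ of $\pi(y)$. A lift from $x$ lies in $G$, by
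\eqref{removed}. So $f$ takes the value $y$. This proves Theorem~\ref{real}.

If $P$ is empty, the identity is the required mapping. Otherwise apply Theorems~\ref{exist} and~\ref{real} with $A=P\cup\{\infty\}$.

For $P=\{0\}$ take $\T=\R$ and $U(x,y,t)=x$. Use the integral curves of $X$ and of $-X$ starting on the plane $\{x=0\}$, with Lebesgue measure on this plane. Then $\omega(\cdot,r)=2r$, and the integral curves meeting a ball of radius $r$ have measure
$\approx r^3$. So this is a flow system. With $a_1=\infty$ and $a_2=0$, the difference $\pi(y)-\log|y|$ is bounded. Theorem~\ref{real} therefore shows that $\log|f|-x$ is bounded. \qed

\section{Proof of Theorem~\ref{T2}}

Take a flow system from Theorem~\ref{exist}. Enumerate the points $\xi_i$ of Section~4 by increasing norm. By (U2) and (U3), each point of $Z_0$ is at bounded $d_\ell$-distance from $W$. So we can split $Z_0$ into clusters of bounded size and bounded
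$d_\ell$-diameter, where the $i$-th cluster contains the zeros in $B(\xi_i,s(\xi_i))$.

Let $m_i$ be the number of points in the first $i$ clusters. Let $S_j$ contain exactly $\lfloor\Delta_jm_i\rfloor-\lfloor\Delta_jm_{i-1}\rfloor$ points of the $i$-th cluster. The number $N_0$ does not depend on $\eps'$. So by \eqref{many}, for small $\eps'$ we
can choose the sets $S_j$ to be abundant. Let $f$ be the mapping of Proposition~\ref{final}, and put
$$N(r)=\#\{z\in Z_0:|z|<r\}.$$

By (U2) and (U3), the curves starting $C$-close to a point $\xi_i$ have measure $\approx1$. The curves starting in $B(0,r)$ have measure $\approx\omega(0,r)^3$. Hence $N(r)\approx\omega(0,r)^3$ for large $r$, and $N(2r)\lesssim N(r)$.

For $|x|\le2r$, condition (U1) gives $\omega(x,r)\approx\omega(0,r)\gtrsim r^{c}$, and hence $s(x)\lesssim r^{1-2\sigma}$ for some $\sigma>0$. So, for large $r$, a bounded $d_\ell$-displacement changes the norm of such a point by less than $r^{1-\sigma}$. Put
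$r^\pm=r\pm r^{1-\sigma}$. By the choice of $S_j$, for large $r$,
\begin{equation}\label{count1}
(1-\Delta_j)N(r^-)-1\le n(r,a_j)\le(1-\Delta_j)N(r^+)+1.
\end{equation}

Let $a\notin A$, and join $b$ to $a$ by a path in $S^3\setminus A$. By finite type, its lifts under $f$ have bounded $d_\ell$-diameter. The essentially separate lifts, see \cite[Section~3]{MV}, match the $b$-points with the $a$-points, counted with multiplicity.
So for $r\ge r(a)$,
\begin{equation}\label{count2}
N(r^-)\le n(r,a)\le N(r^+).
\end{equation}

For large $k$, let $E\cap[2^k,2^{k+1})$ be the set of $r$ with $\log N(r^+)-\log N(r^-)>1/k$. The increasing function $\log N$ grows by a bounded amount on $[2^{k-1},2^{k+2}]$. So this set has logarithmic measure $\lesssim k2^{-\sigma k}$, and $\int_Edr/r<\infty$.
By \eqref{count1} and \eqref{count2}, as $r\to\infty$ outside $E$,
$$\frac{n(r,a_j)}{N(r)}\to1-\Delta_j,\qquad\frac{n(r,a)}{N(r)}\to1\quad(a\notin A).$$

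It remains to compare $N(r)$ with $\nu(r,1)$. By finite type, each cell contains boundedly many $a$-points, uniformly in $a$. Such a cell lies either where $u$ is bounded or where $\dist(U,\pi(a))$ is bounded. Each of these cells is $C$-close to curves of measure at
least $c$, by (U3). Each curve is $C$-close to boundedly many of them, by (U2). Using (U3) again, we get
$$n(r,a)\lesssim\omega(0,r)^3\approx N(r)$$
for large $r$, uniformly in $a$. By dominated convergence, $\nu(r,1)/N(r)\to1$ as $r\to\infty$ outside $E$. Theorem~\ref{T2} follows. \qed

\end{document}
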